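\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Localization in the reduced Hartree-Fock theory]{Anderson Localization in the Reduced Hartree-Fock Theory with Coulomb Interaction}
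\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization for the self-consistent Hamiltonian of an infinite disordered crystal in the reduced Hartree-Fock and Kohn-Sham theories with Coulomb interaction, at positive temperature in the semi-classical regime. The result holds up to any energy below the classical percolation threshold. It requires neither a weak interaction nor a regular distribution of the disorder. For a binary alloy, we also show that screening replaces the Lifshitz tail by a much heavier one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Reduced Hartree-Fock equation}
The electrons of a disordered semi-conductor move in a potential which they partly create. Density functional theory describes this by a nonlinear equation for a one-body Hamiltonian $H$. Given a band-offset potential $V$ and a density $\kappa$ of dopants or nuclei on $\R^3$, the electric potential $\phi$ and the electron density $\rho$ solve
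\begin{equation}\label{KS}
\begin{aligned}
 H&=-\eps^2\Delta+U, &\qquad U&=V-\phi+\eps^2g(\rho),\\
 \rho&=(2\pi\eps)^3\den f_\theta(H), & -\Delta\phi&=\kappa-\rho .
\end{aligned}
\end{equation}
Here $\eps$ is the semi-classical parameter, $\den A$ is the diagonal of the continuous integral kernel of $A$, and
\[
 f_\theta(t)=\frac1{\theta+e^{\beta t}},\qquad \theta=e^{\beta\mu}.
\]
Thus $\theta f_\theta$ is the Fermi-Dirac distribution with inverse temperature $\beta$ and chemical potential $\mu$. For $g=0$, \eqref{KS} is the reduced Hartree-Fock (REHF) equation. A nonzero $g$ gives a Kohn-Sham equation with a local exchange-correlation potential, such as $g(\rho)=-c\rho^{1/3}$.

Two choices of $\theta$ are of particular interest. The choice $\theta=1$ is the usual mean-field scaling of a degenerate electron gas. The choice $\theta=(2\pi\eps)^3$, $g=0$ is the semi-conductor equation of Chenn, Mayboroda, Wang and Zhang \cite{CMWZ}, after a constant is moved between $\mu$ and $\phi$. If $\eps\to0$ and $\theta\to\theta_0$, the formal limit of \eqref{KS} is
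\begin{equation}\label{PB}
 -\Delta\phi^0=\kappa-n(U^0),\qquad U^0=V-\phi^0,\qquad
 n(t)=\int_{\R^3}f_{\theta_0}(\xi^2+t)\,d\xi .
\end{equation}
This is the Thomas-Fermi equation at positive temperature if $\theta_0>0$, and the Poisson-Boltzmann equation if $\theta_0=0$.

\subsection{Landscape theory and Anderson localization}
The Landscape theory \cite{FM,ADFJM} pictures the low-lying states of $H$ as confined to the wells of an effective potential. This picture leads to the Poisson-Landscape (PL) equation \cite{PS}, in which the density produced by a potential $X$ is replaced by
\begin{equation}\label{PL}
 F_{\rm PL}(X)=\int_{\R^3}f_\theta\big(\xi^2+u^{-1}+V_{\rm cut}\big)\,d\xi,
 \qquad(-\eps^2\Delta+X-V_{\rm cut})u=1 .
\end{equation}
In \cite{CMWZ}, small solutions of the PL and REHF equations on a fixed torus were shown to be close as $\eps\to0$. This leaves the premise of the picture untested. Are the states of the self-consistent Hamiltonian of an infinite random sample localized, and up to which energy? The first question was raised for the REHF theory by Canc\`es, Lahbabi and Lewin \cite{CLL}, who constructed its disordered ground states. On the second, Ziman's heuristic \cite{Zi} predicts localization until the classically allowed region percolates. A Landscape version of this criterion is tested numerically in \cite{FPDM}.

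For linear operators the theory is far advanced. Localization near the bottom of the spectrum holds for Bernoulli disorder in the continuum \cite{BK,GK} and on the lattice \cite{LLZ}. A recent preprint \cite{OAI} gives pure point spectrum at all energies on $\Z^2$ for uniformly distributed disorder. Away from the spectral edge, Bernoulli disorder is delicate because identical wells are resonant. For instance, the large disorder theorem of \cite{Li} excludes neighborhoods of the levels of small wells.

For self-consistent operators, localization was proved by Ducatez \cite{Du} when the Fermi level lies in a gap, and by Matos and Schenker \cite{MS} and Matos \cite{Ma} at positive temperature. These results concern lattice models with weak short-range interactions. For the Coulomb interaction at positive temperature, screening of small perturbations was established in \cite{Le,CS}, and stationary solutions for small disorder were constructed in \cite{CZ}. We know of no earlier localization theorem for a self-consistent Coulomb Hamiltonian.

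The usual proofs fail at the Wegner estimate. The potential $U$ depends nonlinearly on all the random variables, and it is not monotone in $V$. In fact, raising $V$ by a constant raises $\phi$ by the same constant and does not change $H$.

Our approach takes the Wegner estimate from the screening itself. We show that \eqref{KS}, although nonlocal, obeys a comparison principle when $\eps$ is small compared with the screening length. Consequently each impurity has a Debye tail with a definite sign and an exponential \emph{lower} bound. The tails of distant impurities move the levels of a well by an amount $e^{-Cr}$ at distance $r$. Tunneling over that distance has amplitude $e^{-cr/\eps}$, which is much smaller, so resonances are destroyed.

\subsection{Results}
Let $\square_j=j+[0,1)^3$ for $j\in\Z^3$, and let $\chi_j$ be its indicator function. We write $Q_R(x)=x+(-R,R)^3$, and $B(x,r)$ for a Euclidean ball. The Dirichlet restriction of $H$ to an open set $Q$ is $H_Q$. All potentials are real valued.

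Fix $\delta\ge0$, $0<\kappa_-\le\kappa_+$, and a bounded function $\sigma\ge0$ which vanishes outside $\square_0$ and has integral $1$. A \emph{configuration} is an element $\om=(v_j,\kappa_j)_{j\in\Z^3}$ of $\Om=([0,\delta]\times[\kappa_-,\kappa_+])^{\Z^3}$. It defines
\[
 V=\sum_jv_j\chi_j,\qquad \kappa=\sum_j\kappa_j\,\sigma(\cdot-j).
\]

\begin{assumption}[Semi-classical regime]\label{A1}
The numbers $\beta>0$, $\theta_0\ge0$ and the locally Lipschitz function $g:(0,\infty)\to\R$ are fixed. Moreover $0<\eps\le1$, $\theta>0$ and $|\theta-\theta_0|\le\eps$.
\end{assumption}

\begin{assumption}[Disorder]\label{A2}
The families $(v_j)$ and $(\kappa_j)$ are i.i.d. and independent of each other. At least one of them is not deterministic.
\end{assumption}

This covers the random band offsets of \cite{CMWZ} and, with $\delta=0$, crystals with random nuclear charges as in \cite{CLL,CZ}. We write $X\lesssim X'$ if $X\le CX'$ with $C$ independent of $\eps$, $\theta$ and $\om$, and $X\approx X'$ if $X\lesssim X'\lesssim X$. A constant that may depend on $\eps$ is written $C_\eps$.

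For each $\om$, equation \eqref{PB} has a unique bounded solution (Appendix \ref{app:PB}). Our first result is deterministic. It constructs the quantum solution and bounds the Debye tails from both sides.

\begin{theorem}[Screening]\label{thm:screen}
Let Assumption \ref{A1} hold, and fix any $S\ge\sup_\om\|\phi^0_\om\|_\infty+\delta+2$. There are $\eps_0,m,m'>0$ such that for $\eps\le\eps_0$ and every $\om\in\Om$, equation \eqref{KS} has exactly one solution with $\|\phi\|_\infty,\|U\|_\infty\le S$. It has the following properties.
\begin{enumerate}
\item $\|U_\om-U^0_\om\|_\infty\lesssim\eps^{1/2}$.
\item If $\om$ and $\om'$ agree at all sites within distance $r$ of a measurable set $Q$, then
\begin{equation}\label{upper}
 \|U_\om-U_{\om'}\|_{L^\infty(Q)}\lesssim e^{-mr}.
\end{equation}
\item If $\om'\in\Om$ is obtained from $\om$ by raising one variable $v_j$ or $\kappa_j$ by $s>0$, then
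\begin{equation}\label{lower}
 U_\om(x)-U_{\om'}(x)\ge s\,e^{-m'|x-j|}\qquad\text{for a.e. $x$ with }|x-j|\ge4 .
\end{equation}
\end{enumerate}
Properties (2) and (3) also hold for $U^0$.
\end{theorem}

From now on $H=H_\om$ is the Hamiltonian of this solution. Under Assumption \ref{A2} it is an ergodic operator, with integrated density of states $N(E)=\EE\Tr\chi_01_{(-\infty,E]}(H)\chi_0$. We recall that $dN$ is the vague limit of the eigenvalue counting measures per volume in large cubes, and that its support is the almost sure spectrum \cite{PF}.

\begin{definition}
The \emph{classically allowed region} at energy $E$ is the closed set
\[
 \A_E=\bigcup_j\big\{x\in\overline{\square_j}:\ v_j-\phi^0(x)\le E\big\}.
\]
It \emph{crosses} $Q_{2L}(x)$ if a connected subset of $\A_E\cap\overline{Q_{2L}(x)}$ meets both $\overline{Q_L(x)}$ and $\partial Q_{2L}(x)$. For integer $L$, let $\pi_E(L)$ be the probability that $\A_E$ crosses $Q_{2L}(0)$. The \emph{percolation threshold} is
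\[
 E_c=\sup\big\{E:\ \liminf_{L\to\infty}\pi_E(L)=0\big\}.
\]
\end{definition}

By a union bound, $E\le E_c$ as soon as $\overline{\square_0}$ meets a component of $\A_E$ of diameter at least $L$ with probability $o(L^{-2})$.

\begin{theorem}[Main result]\label{thm:main}
Let Assumptions \ref{A1} and \ref{A2} hold. Let $E_*<E_c$ and $s_*\ge0$, and put $\Pi=1_{(-\infty,E_*]}(H)$. There are $\eps_0,\gamma>0$ such that the following holds for every $\eps\le\eps_0$.
\begin{enumerate}
\item Almost surely, the spectrum of $H$ in $(-\infty,E_*]$ is pure point, and every eigenfunction $\psi$ with eigenvalue in this range satisfies
\[
 \limsup_{|x|\to\infty}\frac{\log|\psi(x)|}{|x|}\le-\frac\gamma\eps .
\]
\item Almost surely, $\sup_{t\in\R}\big\||x|^se^{-itH}\Pi\chi_0\big\|$ is finite for all $s\ge0$. For $s\le s_*$ it has finite expectation.
\end{enumerate}
\end{theorem}

The localized range is never empty, and it contains a number of states of order $\eps^{-3}$ per unit volume. To state this, let $E_-$ be the essential infimum of $U^0_\om(x)$ over $x$ and $\om$.

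\begin{proposition}\label{prop:Ec}
Under Assumptions \ref{A1} and \ref{A2}, we have $E_c>E_-$ and
\begin{equation}\label{Weyl}
 \lim_{\eps\to0}\eps^3N(E)=\frac1{6\pi^2}\,\EE\int_{\square_0}(E-U^0)_+^{3/2}.
\end{equation}
Suppose moreover that $(v_0,\kappa_0)$ takes a fixed host value with probability $1-p$. If $E_{\rm h}$ is the infimum of $U^0$ for the pure host crystal, then $\liminf_{p\to0}E_c\ge E_{\rm h}$.
\end{proposition}

Thus, in a dilute alloy, Theorem \ref{thm:main} covers the impurity states up to a small neighborhood of the host band edge, with no exceptional energies. The Fermi level can lie inside $(E_-,E_c)$; see Remark \ref{rmk:Fermi}.

Our last result shows that $H$ differs qualitatively from the linear operator $-\eps^2\Delta+V$. For a binary alloy, the latter has the Lifshitz tail $\exp(-t^{-3/2+o(1)})$ at distance $t$ from the bottom of its spectrum \cite{PF}.

\begin{theorem}[Band tail]\label{thm:tail}
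Let Assumptions \ref{A1} and \ref{A2} hold, with $\kappa_j$ deterministic and $v_j\in\{0,\delta\}$. Let $E_0$ be the bottom of the almost sure spectrum of $H$. For small $\eps$ there are $c,C>0$ such that, for all small $t>0$,
\[
 \exp\big(-C\log^3(1/t)\big)\le N(E_0+t)\le\exp\big(-c\log^3(1/t)\big).
\]
\end{theorem}

The reason is that a large low region is screened, so that the deepest well is a single isolated cell.

\begin{remark}
Fix $V_{\rm cut}\le-2S-1$. The proofs also apply to the PL equation $-\Delta\phi_{\rm PL}=\kappa-F_{\rm PL}(V-\phi_{\rm PL})$, and all the results above hold for $-\eps^2\Delta+V-\phi_{\rm PL}$. In particular $\|\phi-\phi_{\rm PL}\|_{L^\infty(\R^3)}\lesssim\eps^{1/2}$.
\end{remark}

\begin{remark}
The temperature is arbitrary but fixed, and $\eps_0$ depends on it. We treat neither zero temperature, which is the setting of \cite{CLL}, nor the joint limit $\beta\approx\log(1/\eps)$ of \cite{CMWZ}. We prove nothing about delocalization above $E_c$. We also do not prove that $E_c$ equals the threshold for an unbounded component of $\A_E$.
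\end{remark}

Section \ref{sec:density} studies the density as a function of the potential. Theorem \ref{thm:screen} is proved in Section \ref{sec:screen}, and Section \ref{sec:Wegner} derives from it a Wegner estimate and Proposition \ref{prop:Ec}. Section \ref{sec:main} reduces Theorem \ref{thm:main} to two multiscale estimates, which are proved in Sections \ref{sec:det} and \ref{sec:prob}. Theorem \ref{thm:tail} is proved in Section \ref{sec:tail}.

\section{Electron density in the semi-classical regime}\label{sec:density}

We need only three properties of the density. It responds to the potential on the length scale $\eps$, it decreases when the potential is raised by a constant, and it is nearly classical for constant potentials. For a finite positive measure $\nu$ on $\R^3$, write $(\nu_\eps h)(x)=\int h(x-\eps z)\,d\nu(z)$.

\begin{definition}\label{def:reg}
An $\eps$-dependent map $F:\{\|X\|_\infty\le2S\}\to L^\infty(\R^3)$ is \emph{regular} if there are $a,b,K>0$ and a rotation invariant measure $\nu$ with $\int e^{a|z|}d\nu\le K$, all independent of $\eps$, such that the following holds for small $\eps$. For any $X,X'$ there is a linear operator $M$ on $L^\infty$ with
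\begin{equation}\label{reg}
 F(X)-F(X')=-M(X-X'),\qquad M1\ge b,\qquad |Mh|\le\nu_\eps|h|\ \text{ for all }h .
\end{equation}
Moreover $|F(t)-n(t)|\le K\eps$ for constant potentials $t$.
\end{definition}

No sign is required of the kernel of $M$. The classical map $X\mapsto n(X)$ is regular, with $\nu$ a point mass at the origin. For the quantum density, put $S'=2S+1$ and
\[
 D(U)=(2\pi\eps)^3\den f_\theta(-\eps^2\Delta+U),\qquad\|U\|_\infty\le S'.
\]

\begin{lemma}\label{lem:D}
There are constants $0<\rho_-<\rho_+$ with $\rho_-\le D(U)\le\rho_+$. The map $D$ satisfies the conditions of Definition \ref{def:reg} on the ball $\|U\|_\infty\le S'$.
\end{lemma}

\begin{proof}
The condition on constant potentials follows from $|f_\theta(t)-f_{\theta_0}(t)|\le\eps e^{-2\beta t}$. For the other claims we dilate by $\eps$ and consider $h_U=-\Delta+U$. On $[-S',\infty)$ we have $f_\theta(t)\approx-f_\theta'(t)\approx e^{-\beta t}$, and the Feynman-Kac formula gives $\den e^{-\beta h_U}\approx1$. These functions of $h_U$ have continuous kernels \cite[Section B.7]{Si}, so operator inequalities pass to the diagonal. Hence
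\begin{equation}\label{diag}
 \den f_\theta(h_U)\approx1,\qquad-\den f'_\theta(h_U)\approx1 .
\end{equation}

Let $R_U=(h_U-z)^{-1}$, and let $\Gamma$ be the contour of Appendix \ref{app:res}. Cauchy's formula and the resolvent identity give
\begin{gather*}
 \den f_\theta(h_U)(x)-\den f_\theta(h_{U'})(x)=\int G_{U,U'}(x,y)\,(U-U')(y)\,dy,\\
 G_{U,U'}(x,y)=\frac1{2\pi i}\int_\Gamma f_\theta(z)R_U(x,y)R_{U'}(y,x)\,dz .
\end{gather*}
By Lemma \ref{lem:kernel},
\begin{equation}\label{Gbound}
 |G_{U,U'}(x,y)|\lesssim(1+|x-y|^{-2})\,e^{-2a|x-y|}.
\end{equation}
The same lemma and the resolvent identity give $|R_U(x,y)-R_{U'}(x,y)|\lesssim(1+|z|)^2\|U-U'\|_\infty$. Therefore $G_{U,U'}$, as an operator on $L^\infty$, is a Lipschitz function of $(U,U')$. It follows that $U\mapsto\den f_\theta(h_U)$ is $C^1$, with derivative $G_{U,U}$. We take
\[
 M=-(2\pi)^3\int_0^1G_{U_t,U_t}\,dt,\qquad U_t=tU+(1-t)U'.
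\]
Since $G_{U,U}1=\den f_\theta'(h_U)$, \eqref{diag} gives $M1\gtrsim1$. After the dilation is undone, \eqref{Gbound} gives the last condition in \eqref{reg}, with $d\nu=C(1+|z|^{-2})e^{-2a|z|}dz$.
\end{proof}

For small $\eps$ and $\|X\|_\infty\le2S$, the map $\rho\mapsto D(X+\eps^2g(\rho))$ is a contraction of $\{\rho_-\le\rho\le\rho_+\}\subset L^\infty$. We call its fixed point $F_{\rm KS}(X)$.

\begin{proposition}\label{prop:reg}
The maps $F_{\rm KS}$ and, for fixed $V_{\rm cut}\le-2S-1$, $F_{\rm PL}$ are regular.
\end{proposition}

\begin{proof}
Let $\rho=F_{\rm KS}(X)$ and $\rho'=F_{\rm KS}(X')$. Write $g(\rho)-g(\rho')=\alpha\,(\rho-\rho')$, where $\|\alpha\|_\infty\lesssim1$. Let $M_0,\nu_0,K_0$ be given by Lemma \ref{lem:D}. Then
\[
 \rho-\rho'=-M_0\big(X-X'+\eps^2\alpha(\rho-\rho')\big),
\]
so we may take $M=\sum_{i\ge0}(-\eps^2M_0\alpha)^iM_0$. For small $\eps$, this operator is dominated by the measure $\nu=\sum_{i\ge0}(2K_0)^{-i}\nu_0^{*(i+1)}$, and $\int e^{a|z|}d\nu\le2K_0$. The other two conditions follow from $M1=M_01+O(\eps^2)$ and $F_{\rm KS}=D+O(\eps^2)$.

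For $F_{\rm PL}$, let $G=(-\eps^2\Delta+X-V_{\rm cut})^{-1}$. Its kernel is positive and at most that of $(1-\eps^2\Delta)^{-1}$, and $u=G1\approx1$. We have $u-u'=-G\big(u'(X-X')\big)$ and $F_{\rm PL}(X)-F_{\rm PL}(X')=\alpha\,(u-u')$ with $\alpha\approx1$. So $Mh=\alpha\,G(u'h)$ satisfies \eqref{reg}. For a constant potential $t$ we have $u^{-1}+V_{\rm cut}=t$, which gives the remaining condition.
\end{proof}

\section{Comparison principle and screening}\label{sec:screen}

Let $F$ be regular. Put $\lambda^2=2K$ and $Y=(-\Delta+\lambda^2)^{-1}$, which is convolution with $Y(x)=e^{-\lambda|x|}/(4\pi|x|)$. The bounded solutions of $-\Delta\phi=\kappa-F(V-\phi)$ are the fixed points of
\[
 T\phi=Y\big(\kappa+\lambda^2\phi-F(V-\phi)\big).
\]
This is a form of Kerker's iteration \cite{Ke}; see also \cite{Le}. By \eqref{reg},
\[
 T\phi-T\phi'=P(\phi-\phi'),\qquad P=Y(\lambda^2-M).
\]
The operator $\lambda^2-M$ need not preserve positivity. The key observation is that $P$ does.

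\begin{lemma}[Comparison principle]\label{lem:comp}
Let $\eps\lambda\le a$. For every bounded $h\ge0$,
\begin{equation}\label{comp}
 Y\nu_\eps h=\nu_\eps Yh\le K\,Yh,\qquad K\,Yh\le Ph\le3K\,Yh .
\end{equation}
Moreover $\|P\|_{L^\infty\to L^\infty}=\|P1\|_\infty\le1-b/\lambda^2$.
\end{lemma}

\begin{proof}
By Newton's theorem for the Yukawa potential, the mean of $Y(x-z)$ over the sphere $|z|=r$ is
\[
 \frac{\sinh\lambda r_<}{\lambda r_<}\cdot\frac{e^{-\lambda r_>}}{4\pi r_>}\le e^{\lambda r}Y(x),
 \qquad r_<=\min(r,|x|),\quad r_>=\max(r,|x|).
\]
Since $\nu$ is rotation invariant, $\int Y(x-\eps z)\,d\nu(z)\le KY(x)$. This is the first inequality. It implies $|YMh|\le KYh$, and hence the second. Finally, $P1=Y(\lambda^2-M1)\le1-b/\lambda^2$.
\end{proof}

We will also use the weight $w(x)=e^{-\lambda|x|}/(1+|x|)$. Its logarithm is $(\lambda+1)$-Lipschitz, and
\begin{equation}\label{Yw}
 Y\chi_0\approx Y\sigma\approx w,\qquad|Yh(x)|\lesssim\sum_iw(x-i)\,\|h\|_{L^2(\square_i)} .
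\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:screen}]
We take $F=F_{\rm KS}$.

\smallskip\noindent\textbf{Step 1: Existence and uniqueness.}
A solution with $\|\phi\|_\infty,\|U\|_\infty\le S$ has $\rho_-\le\rho\le\rho_+$. So $\rho=F(V-\phi)$, and $\phi$ is a fixed point of $T$. By Lemma \ref{lem:comp}, $T$ has Lipschitz constant at most $1-b/\lambda^2$ on $\{\|\phi\|_\infty\le S\}$. This proves uniqueness.

For constants $t$ we have $|F(U^0)-n(t)|\le K\eps+\nu_\eps|U^0-t|$ almost everywhere. We let $t\to U^0(x)$ through rational values and use that $\phi^0$ is uniformly Lipschitz. This gives
\[
 |F(U^0)-n(U^0)|(x)\lesssim\eps+e^{-a\dist(x,\partial\square_i)/\eps},\qquad x\in\square_i .
\]
The $L^2(\square_i)$ norm of the right side is $O(\eps^{1/2})$. Since $T\phi^0-\phi^0=Y(n(U^0)-F(U^0))$, \eqref{Yw} gives $\|T\phi^0-\phi^0\|_\infty\lesssim\eps^{1/2}$. So $T$ maps a ball of radius $C\eps^{1/2}$ about $\phi^0$ into itself. This proves existence and (1).

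\smallskip\noindent\textbf{Step 2: Upper bound.}
For two configurations, put $h=\phi_{\om'}-\phi_\om$, and define $\dot V,\dot\kappa,\dot\rho$ as the corresponding differences. By \eqref{reg}, $\dot\rho=M(h-\dot V)$. The Poisson equation then gives
\begin{equation}\label{series}
 h=Ph+h_1=\sum_{i\ge0}P^ih_1,\qquad h_1=Y(\dot\kappa+M\dot V).
\end{equation}
Let $\varpi(x)=\min\{1,e^{-m(r-\dist(x,Q))}\}$. Since $\log\varpi$ is $m$-Lipschitz, Lemma \ref{lem:comp} gives
\[
 P\varpi\le\Big(1-\frac b{\lambda^2}+3K\int Y(z)(e^{m|z|}-1)\,dz\Big)\varpi\le\Big(1-\frac b{2\lambda^2}\Big)\varpi
\]
if $m<\lambda/2$ is small enough. Also $Y\varpi\lesssim\varpi$ and $\nu_\eps\varpi\lesssim\varpi$. Under the hypothesis of (2), $|\dot V|+|\dot\kappa|\lesssim\varpi$. Hence $|h_1|$, $|h|$ and $|\dot\rho|$ are in turn bounded by $C\varpi$, which proves \eqref{upper}.

The same argument with $\varpi=1$ gives $\|U_\om-U_{\om'}\|_\infty\lesssim\sup_j|\om_j-\om_j'|$. Together with \eqref{upper}, this shows that $\om\mapsto U_\om$ is continuous from $\Om$ to $L^\infty_{\rm loc}$. It commutes with lattice translations by uniqueness. So $H_\om$ is ergodic under Assumption \ref{A2}.

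\smallskip\noindent\textbf{Step 3: Lower bound.}
In the situation of (3), we claim that $h_1\approx s\,w(\cdot-j)$. If $\kappa_j$ is raised, this is \eqref{Yw}. If $v_j$ is raised, write
\[
 M\chi_j=(M1)\chi_j+\mathcal R,\qquad\mathcal R=(1-\chi_j)M\chi_j-\chi_jM(1-\chi_j).
\]
Since $b\le M1\le K$, we have $Y((M1)\chi_j)\approx w(\cdot-j)$. By \eqref{reg}, $|\mathcal R(x)|\le Ke^{-a\dist(x,\partial\square_j)/\eps}$. So for small $\eps$,
\[
 \|\mathcal R\|_{L^2(\square_i)}\lesssim\eps^{1/2}e^{-(\lambda+2)|i-j|}.
\]
Now \eqref{Yw} gives $|Y\mathcal R|\lesssim\eps^{1/2}w(\cdot-j)$, and the claim follows. All terms of the series \eqref{series} are therefore positive, and
\begin{equation}\label{mono}
 \phi_{\om'}-\phi_\om=h\ge h_1\gtrsim s\,w(\cdot-j)\qquad\text{on }\R^3 .
\end{equation}

It remains to control the exchange-correlation term. By \eqref{comp} and \eqref{series}, $h\approx Y(h+s\chi_j)$, and hence $\nu_\eps h\lesssim h$. For $|x-j|\ge4$ we also have $\nu_\eps\chi_j(x)\le Ke^{-a|x-j|/(2\eps)}\lesssim w(x-j)$. Thus $|\dot\rho|\lesssim h$ in this region, and there
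\[
 U_\om-U_{\om'}\ge h-C\eps^2|\dot\rho|\ge h/2 .
\]
This proves \eqref{lower} for a large enough $m'$. Steps 2 and 3 apply equally to $F=n$, $g=0$. So \eqref{upper}, \eqref{lower} and \eqref{mono} hold for the classical solution as well.
\end{proof}

\section{Consequences of the screening bounds}\label{sec:Wegner}

We call a function $\Phi:L^\infty(Q)\to\R$ a \emph{level} on $Q$ if it is nondecreasing and $\Phi(X+t)=\Phi(X)+t$ for constants $t$. A level is $1$-Lipschitz. The two examples we use are the $i$-th Dirichlet eigenvalue of $-\eps^2\Delta+X$ on $Q$, and the essential infimum of $X$. To \emph{reset} a site $j$ means to replace $(v_j,\kappa_j)$ by $(0,\kappa_-)$.

The next estimate uses only sites outside $Q$. For linear models with prescribed long-range single-site potentials, distant sites were used in this way by Bourgain \cite{Bo} and Chulaevsky \cite{Ch}. Sperner's lemma was brought into the subject in \cite{BK}, and the reduction of a general distribution to coin flips follows the idea of \cite{AGKW}.

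\begin{proposition}[Wegner estimate]\label{prop:Wegner}
Let Assumptions \ref{A1} and \ref{A2} hold, with $\eps$ as in Theorem \ref{thm:screen}. For every integer $J\ge1$ there are $A_J,R_J$, independent of $\eps$, with the following property. If $R\ge R_J$ and $\Phi$ is a level on a set $Q\subset Q_R(x_0)$, then
\[
 \PP\big(|\Phi(U_\om)-E|\le e^{-A_JR}\big)\le R^{-J}\qquad\text{for all }E\in\R .
\]
The same holds for $U^0_\om$.
\end{proposition}

\begin{proof}
Suppose that $v_0$ is not deterministic; the other case is identical. Choose $s_0,p_0>0$ such that two independent copies of $v_0$ differ by at least $s_0$ with probability $p_0$. Let $A=\max(4,12m'/m)$ and $A_J=4m'A^J$. For $1\le i\le J$, put
\[
 r_i=A^iR,\qquad\Sigma_i=\{j:\ r_i\le|j-x_0|<2r_i\},\qquad\eta_i=\tfrac15s_0e^{-3m'r_i}.
\]
If $x\in Q$ and $j\in\Sigma_i$, then $r_i/2\le|x-j|\le3r_i$.

Let $\Phi_i$ be the value of $\Phi(U_\om)$ after the sites of $\Sigma_{i+1}\cup\dots\cup\Sigma_J$ are reset. By \eqref{upper}, $|\Phi_i-\Phi(U_\om)|\le Ce^{-4m'r_i}\le\eta_i$ for large $R$. Also $e^{-A_JR}\le\eta_i$. So the event in the proposition is contained in each of the events
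\[
 \mathcal F_i=\{|\Phi_i-E|\le2\eta_i\}.
\]

We estimate the probability of $\mathcal F_i$ when all variables other than $(v_j)_{j\in\Sigma_i}$ are fixed. Generate each of these $v_j$ by drawing two independent copies and selecting one with a fair coin. By Chebyshev's inequality, except with probability $C/|\Sigma_i|$, the number $l$ of pairs that differ by at least $s_0$ is at least $p_0|\Sigma_i|/2$. Condition on all the pairs, and on the coins of the pairs that differ by less than $s_0$.

Then $\Phi_i$ is a function on $\{0,1\}^l$, where $1$ selects the larger copy. By \eqref{lower}, it drops by at least $5\eta_i$ whenever a coordinate is raised. Hence $\mathcal F_i$ is an antichain. By Sperner's lemma it has at most $\binom l{\lfloor l/2\rfloor}\le2^ll^{-1/2}$ elements. So the conditional probability of $\mathcal F_i$ is at most $C|\Sigma_i|^{-1/2}$, which is at most $1/R$ for large $R$.

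The event $\mathcal F_i$ does not depend on the sites of $\Sigma_{i+1},\dots,\Sigma_J$. Integrating over $\Sigma_J,\Sigma_{J-1},\dots,\Sigma_1$ in this order gives $\PP(\bigcap_i\mathcal F_i)\le R^{-J}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Ec}]
Let $e_j=\inf_{\square_j}U^0$. Given $\eta\in(0,1/2)$, use \eqref{upper} to choose $r\ge2$, $r\approx\log(1/\eta)$, so that changing the sites at distance more than $r$ from $\square_j$ changes $e_j$ by at most $\eta$. We claim that, for a small absolute constant $c_0$,
\begin{equation}\label{Peierls}
 \PP(e_0\le E+2\eta)\le c_0r^{-3}\quad\Longrightarrow\quad E\le E_c .
\end{equation}
Mark the site $j$ if $e_j\le E+\eta$ after those distant sites are reset. The closed marked cubes cover $\A_E$, and a site is marked with probability at most $c_0r^{-3}$. Divide $\Z^3$ into blocks of side $\lceil10r\rceil$. A block contains a marked site with probability at most $Cc_0$, and these events are independent for pairwise non-touching blocks. There are at most $26^l$ chains of $l$ distinct touching blocks from a given block, and each contains at least $l/27$ pairwise non-touching ones. So $\pi_E(L)\to0$ if $c_0$ is small, which proves \eqref{Peierls}.

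Now take $3\eta=e^{-A_4R}$ and $E=E_-+\eta$, so that $r\approx R$. Since $e_0\ge E_-$ almost surely, Proposition \ref{prop:Wegner} bounds the probability in \eqref{Peierls} by $R^{-4}$. For large $R$ we obtain $E_c\ge E_-+\eta$.

In the dilute case, $\PP(e_0\le E_{\rm h}-2\eta)\lesssim pr^3$. So for each $\eta$ we have $E_c\ge E_{\rm h}-4\eta$ once $p$ is small.

Finally, $U^0$ is uniformly Lipschitz on each cell and $\|U-U^0\|_\infty\to0$ uniformly in $\om$. Hence \eqref{Weyl} follows from Dirichlet-Neumann bracketing on small cubes.
\end{proof}

\section{Proof of the main result: Theorem \ref{thm:main}}\label{sec:main}

We use a multiscale analysis in the tradition of \cite{FS,DK}. As in \cite{KSS}, the dependence on distant sites is cut off to restore independence. The induction starts from percolation barriers, as was done for Landau Hamiltonians in \cite{CH}.

Fix $q\ge20$ with $\frac23(q-12)>s_*+3$. The scales are
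\[
 L_0=3,\qquad L_1=10^4,\qquad L_{k+1}=\lfloor L_k^{3/2}\rfloor\quad(k\ge1).
\]
Choose $\tau>0$ with $E_*+5\tau<E_c$. Then choose an integer $\ell$, as large as needed below, with
\begin{equation}\label{seed}
 (3L_1)^3\,\pi_{E_*+5\tau}(\ell)\le\tfrac12L_1^{-q}.
\end{equation}
Constants may now depend on these choices, and $\eps$ is chosen last. We put $I=[-S,E_*]$, and $\Lambda_L(z)=Q_{\ell L}(\ell z)$ for $z\in\Z^3$. For the block indices $y,z\in\Z^3$, the symbol $|y-z|$ denotes the maximum norm. Let $\om|Q$ be the configuration $\om$ with all sites outside $Q$ reset.

\begin{definition}
Let $E\in I$ and $\eta_L=e^{-L/\sqrt\eps}$.
\begin{enumerate}
\item The block $z$ is \emph{crossed} if $\A_{E_*+4\tau}$, computed for $\om|\Lambda_3(z)$, crosses $\Lambda_2(z)$.
\item The box $\Lambda_L(z)$ is \emph{resonant} if $H_{\Lambda_L(z)}$, computed for $\om|\Lambda_{\eps^{-2/3}L}(z)$, has an eigenvalue in $[E-2\eta_L,E+2\eta_L]$.
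\item The block $z$ is \emph{$0$-bad} if it is crossed or $\Lambda_3(z)$ is resonant.
\item The block $z$ is \emph{$(k+1)$-bad} if the set $\{y:|y-z|\le L_{k+1}\}$ contains two $k$-bad blocks at distance more than $4L_k$, or contains a block $y$ for which $\Lambda_{5L_k}(y)$ is resonant.
\end{enumerate}
A block that is not $k$-bad is \emph{$k$-good}.
\end{definition}

The truncations in this definition are controlled by \eqref{upper}. For large $\ell$,
\begin{equation}\label{truncA}
 \A_{E_*+3\tau}(\om)\subset\A_{E_*+4\tau}(\om|\Lambda_3(z))\subset\A_{E_*+5\tau}(\om)\qquad\text{inside }\overline{\Lambda_2(z)} .
\end{equation}
For small $\eps$ and all $L\ge3$, the truncation in (2) changes $U$ on $\Lambda_L(z)$ by at most $\eta_L$. So the true Hamiltonian satisfies
\begin{equation}\label{truncH}
 \dist\big(E,\spec H_{\Lambda_L(z)}\big)\
 \begin{cases}\le3\eta_L&\text{if $\Lambda_L(z)$ is resonant,}\\ \ge\eta_L&\text{otherwise.}\end{cases}
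\end{equation}

A \emph{solution} is a function $\psi\in H^2_{\rm loc}(\R^3)$ with $H\psi=E\psi$. For a solution we put
\[
 \Psi(z)=\sup_{\Lambda_{1/2}(z)}|\psi|,\qquad\Psi(z,L)=\max_{|y-z|\le L}\Psi(y).
\]
The next two theorems are proved in Sections \ref{sec:det} and \ref{sec:prob}.

\begin{theorem}\label{thm:det}
There is $\gamma_*>0$ such that for small $\eps$ the following holds. If $z$ is $k$-good at $E\in I$, then every solution at energy $E$ satisfies
\[
 \Psi(z)\le e^{-\gamma_*L_k/\eps}\,\Psi(z,L_k).
\]
\end{theorem}

\begin{theorem}\label{thm:prob}
For small $\eps$ there is $k_*$ such that, for $k\ge k_*$ and $|z-z'|>4L_k$,
\[
 \PP\big(\text{$z$ and $z'$ are both $k$-bad at some common }E\in I\big)\le C_\eps L_k^{7-q}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We follow \cite{DK} for the spectrum and \cite{DS} for the dynamics. Let $\mathcal D_k$ be the event that, for some $y$ with $4L_k<|y|\le10L_{k+1}$, the blocks $0$ and $y$ are $k$-bad at a common energy in $I$. By Theorem \ref{thm:prob},
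\begin{equation}\label{Dk}
 \PP(\mathcal D_k)\le C_\eps L_k^{12-q}.
\end{equation}
Almost surely only finitely many $\mathcal D_k$ occur, and the same is true with any other block in place of $0$.

Let $\psi\ne0$ be a polynomially bounded solution with $E\in I$. After a translation, $\Psi(0)>0$. By Theorem \ref{thm:det}, the block $0$ is $k$-bad for all large $k$. So for large $k$, every block with $4L_k<|y|\le10L_{k+1}$ is $k$-good. Starting from a block with $8L_k\le|y|<8L_{k+1}$, we can therefore apply Theorem \ref{thm:det} at least $\lfloor|y|/(4L_k)\rfloor$ times in succession. This gives
\[
 \Psi(y)\le e^{-\gamma_*|y|/(8\eps)}\,\Psi(y,|y|/4).
\]
Hence $\psi$ decays as claimed, with $\gamma=\gamma_*/(16\ell)$. This applies in particular to eigenfunctions, which are bounded by \eqref{ell} below. For a bounded potential, the spectral measure of $H$ is carried by the energies that have a nonzero polynomially bounded solution \cite[Section C.5]{Si}. We have shown that all such energies in $I$ are eigenvalues. Since $H\ge-S$, this proves (1).

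Let $(\psi_i)$ be an orthonormal basis of eigenfunctions for the range of $\Pi$. We have $\sum_i|\psi_i|^2\le e^{E_*}\den e^{-H}\le C_\eps$. With \eqref{ell}, this gives
\begin{equation}\label{Bessel}
 \sum_i\Psi_i(z,L)^2\le C_\eps L^3\qquad(L\ge1).
\end{equation}
Put $\Theta(y)=\sum_i\Psi_i(0)\Psi_i(y)$. Then $\Theta(y)\le C_\eps$, and
\[
 \sup_t\big\||x|^se^{-itH}\Pi\chi_0\big\|\le C_s\sum_y(1+|y|)^s\,\Theta(y).
\]
Let $8L_k\le|y|<8L_{k+1}$, so that $L_k\ge(|y|/8)^{2/3}$. Outside $\mathcal D_k$, one of the blocks $0,y$ is $k$-good at each eigenvalue in $I$. Theorem \ref{thm:det}, the Cauchy-Schwarz inequality and \eqref{Bessel} then give
\[
 \Theta(y)\le C_\eps L_k^3\,e^{-\gamma_*L_k/\eps}.
\]
So the sum over $y$ converges almost surely for every $s$. By \eqref{Dk}, we also have $\EE\,\Theta(y)\le C_\eps(1+|y|)^{-2(q-12)/3}$. By the choice of $q$, this proves (2).
\end{proof}

\section{Deterministic analysis}\label{sec:det}

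We begin with three local estimates.

\begin{lemma}\label{lem:local}
Let $\psi$ be a solution with $|E|\le S$.
\begin{enumerate}
\item For all $x$,
\begin{equation}\label{ell}
 |\psi(x)|\lesssim\eps^{-3/2}\|\psi\|_{L^2(B(x,\eps))},\qquad\eps|\nabla\psi(x)|\lesssim\sup_{B(x,\eps)}|\psi| .
\end{equation}
\item If $U-E\ge\tau>0$ on $B(x,r)$, then
\begin{equation}\label{tunnel}
 |\psi(x)|\le2e^{-r\sqrt\tau/(2\eps)}\max_{\partial B(x,r)}|\psi| .
\end{equation}
\item Let $Q$ be bounded and open, and let $\zeta\in C_c^\infty(Q)$ satisfy $|\nabla\zeta|+|\Delta\zeta|\lesssim1$. If $\zeta=1$ on $B(x,\eps)$, then
\begin{equation}\label{nonres}
 |\psi(x)|\lesssim\frac{\eps^{-3/2}|Q|^{1/2}}{\dist(E,\spec H_Q)}\
 \max\big\{|\psi(x')|:\dist(x',\supp\nabla\zeta)\le\eps\big\}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is interior elliptic regularity after dilation by $\eps$. In (2), Kato's inequality gives $\eps^2\Delta|\psi|\ge\tau|\psi|$. Comparison with the radial solution yields the factor $t/\sinh t\le2e^{-t/2}$, where $t=r\sqrt\tau/\eps$. For (3), combine (1) with the identity $(H_Q-E)\zeta\psi=-\eps^2(2\nabla\zeta\cdot\nabla\psi+\psi\Delta\zeta)$.
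\end{proof}

We show by induction that a $k$-good block satisfies
\begin{equation}\label{ind}
 \Psi(z)\le e^{-\gamma_kL_k/\eps}\,\Psi(z,L_k),\qquad\gamma_{k+1}=\gamma_k\big(1-22L_k/L_{k+1}\big),
\end{equation}
with $\gamma_0>0$ independent of $\eps$. Since $\sum_k22L_k/L_{k+1}<1/2$, Theorem \ref{thm:det} follows with $\gamma_*=\gamma_0/2$.

\subsection{Proof of Theorem \ref{thm:det}: initial scale}
Let $z$ be $0$-good, and let $\A=\A_{E_*+2\tau}$. By Theorem \ref{thm:screen}(1), $U-E\ge\tau$ outside $\A$ for small $\eps$. Fix $r\in(0,1/8)$ with $8r\sup_\om\|\nabla\phi^0_\om\|_\infty\le\tau$.

Any two points $x,x'\in\A$ with $|x-x'|\le8r$ are joined by a path in $\A_{E_*+3\tau}$. Indeed, let $\overline{\square_i}$ and $\overline{\square_j}$ be the cubes that contribute $x$ and $x'$ to $\A$. Since $|x-x'|<1$, they have a common point $x''$ whose coordinates lie between those of $x$ and $x'$. The segments $[x,x'']\subset\overline{\square_i}$ and $[x'',x']\subset\overline{\square_j}$ have length at most $8r$, and they form the required path.

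Let $Z$ consist of $\overline{\Lambda_{1/2}(z)}$ and all points that can be reached from it by finitely many steps of length at most $8r$, each ending in $\A$. Since $z$ is not crossed, the preceding paragraph and \eqref{truncA} show that $Z\subset\Lambda_2(z)$. By construction, the shell $\{0<\dist(\cdot,Z)<8r\}$ does not meet $\A$.

Choose $\zeta$ equal to $1$ within distance $3r$ of $Z$ and to $0$ beyond distance $5r$, with derivatives bounded in terms of $r$. For $\eps\le r$, each point within $\eps$ of $\supp\nabla\zeta$ is the center of a ball of radius $r$ contained in the shell. We apply \eqref{nonres} with $Q=\Lambda_3(z)$, and then \eqref{truncH} and \eqref{tunnel}. This gives
\[
 \Psi(z)\lesssim\eps^{-3/2}e^{3/\sqrt\eps}\,e^{-r\sqrt\tau/(2\eps)}\,\Psi(z,3).
\]
So \eqref{ind} holds for $k=0$ and small $\eps$, with $\gamma_0=r\sqrt\tau/12$.

\subsection{Proof of Theorem \ref{thm:det}: induction step}
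Let $z$ be $(k+1)$-good, and let $\mathcal Q=\{y:|y-z|\le L_{k+1}\}$. Suppose first that $\mathcal Q$ contains a $k$-bad block $y_0$. Then all $k$-bad blocks of $\mathcal Q$ lie within $4L_k$ of $y_0$, and $\Lambda_{5L_k}(y_0)$ is not resonant. Apply \eqref{nonres} in this box, with $\zeta=1$ on $\Lambda_{5L_k-1/4}(y_0)$. For small $\eps$, uniformly in $k$, the prefactor satisfies $C\eps^{-3/2}L_k^{3/2}e^{5L_k/\sqrt\eps}\le\frac12e^{\gamma_kL_k/\eps}$. Hence
\begin{equation}\label{jump}
 \Psi(y_0,4L_k)\le\tfrac12\,e^{\gamma_kL_k/\eps}\max_{|y'-y_0|=5L_k}\Psi(y').
\end{equation}
Let $\mathcal Z=\{y:|y-y_0|\le6L_k\}$ and
\[
 d(y)=\min\big\{|y-z|,\ \dist(z,\mathcal Z)+\dist(y,\mathcal Z)\big\}.
\]
The function $d$ is $1$-Lipschitz, constant on $\mathcal Z$, zero at $z$, and at least $|y-z|-12L_k$. If $\mathcal Q$ has no $k$-bad block, we take $d(y)=|y-z|$ instead.

We may assume $\Psi(z)>0$. Fix $0<\gamma'<\gamma_k$, and let $y$ maximize $\Psi e^{-\gamma'd/\eps}$ over $\mathcal Q$. We claim that $|y-z|>L_{k+1}-10L_k$. Suppose not. If $y$ is $k$-good, then \eqref{ind} gives a block within $L_k$ of $y$ where this function is larger, a contradiction. If $y$ is $k$-bad, then the blocks $y'$ in \eqref{jump} lie in $\mathcal Q$ and are $k$-good. So \eqref{jump} and \eqref{ind} give $y''\in\mathcal Z\cap\mathcal Q$ with $\Psi(y'')\ge2\Psi(y)$. Since $d(y'')=d(y)$, this is again a contradiction.

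Therefore $d(y)\ge L_{k+1}-22L_k$, and
\[
 \Psi(z)\le e^{-\gamma'(L_{k+1}-22L_k)/\eps}\,\Psi(z,L_{k+1}).
\]
Letting $\gamma'\to\gamma_k$ completes the induction and the proof of Theorem \ref{thm:det}.\qed

\section{Probabilistic analysis}\label{sec:prob}

\subsection{Proof of Theorem \ref{thm:prob}: fixed energy}
Fix $E\in I$. We first show that for small $\eps$ and all $L\ge3$,
\begin{equation}\label{res}
 \PP\big(\Lambda_L(z)\text{ is resonant}\big)\le(\eps/L)^{10q}.
\end{equation}
Since $U\ge-S$, only the first $C(L/\eps)^3$ eigenvalues of $H_{\Lambda_L(z)}$ can be at most $E_*+3$. Apply Proposition \ref{prop:Wegner} to each of them, with $J\ge40q+16$ and $R=\ell L\eps^{-1/4}\ge(L/\eps)^{1/4}$. For small $\eps$ we have $R\ge R_J$ and $3\eta_L\le e^{-A_JR}$. By \eqref{truncH}, the probability in \eqref{res} is at most $C(L/\eps)^{3-J/4}$, which proves \eqref{res}.

Let $k_*$ be the first $k$ with $L_{k-1}\ge\eps^{-2}$. For small $\eps$ we have $L_{k_*}\le L_{k_*-2}^{9/4}\le\eps^{-5}$. For $k\ge1$, whether $z$ is $k$-bad is decided by crossings and by the resonance of at most $L_k^4$ boxes. All of them are centered within $L_1+\dots+L_k\le\frac32L_k$ of $z$. Each of these events depends only on sites within $5\eps^{-2/3}L_{k-1}$ blocks of its center, and this number is at most $L_k/2$ if $k\ge k_*$. Thus
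\begin{equation}\label{range}
 \text{for $k\ge k_*$, the $k$-status of $z$ depends only on the sites in $\Lambda_{2L_k}(z)$.}
\end{equation}
Let $p_k$ be the probability that a block is $k$-bad. We claim that
\begin{equation}\label{pk}
 p_k\le L_k^{-q}\qquad(k\ge k_*).
\end{equation}

To reach the scale $k_*$, delete all resonance conditions from the definition of bad blocks, and let $\tilde p_k$ be the resulting probabilities. These modified events have the locality property in \eqref{range} for all $k\ge1$. Hence $\tilde p_{k+1}\le(3L_{k+1})^6\tilde p_k^{\,2}$. Also $\tilde p_1\le\frac12L_1^{-q}$, by \eqref{seed} and \eqref{truncA}. For $k\ge1$ and $q\ge20$,
\begin{equation}\label{arith}
 (3L_{k+1})^6L_k^{-2q}\le3^6L_{k+1}^{6-4q/3}\le\tfrac12L_{k+1}^{-q}.
\end{equation}
So $\tilde p_k\le\frac12L_k^{-q}$ for all $k\ge1$. The two notions of badness agree when none of the boxes involved is resonant. Therefore \eqref{res} gives
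\[
 p_{k_*}\le\tfrac12L_{k_*}^{-q}+L_{k_*}^4\eps^{10q}\le L_{k_*}^{-q}.
\]
For $k\ge k_*$, \eqref{range} and \eqref{res} give
\[
 p_{k+1}\le(3L_{k+1})^6p_k^2+(3L_{k+1})^3L_k^{-10q}.
\]
With \eqref{arith}, this proves \eqref{pk} by induction.

\subsection{Proof of Theorem \ref{thm:prob}: all energies}
Reductions of this kind to a fixed energy appear in \cite{ETV}. Let $\mathcal E(z)\subset I$ be the set of energies at which $z$ is $k$-bad. It is formed by finite unions and intersections from $\emptyset$, $I$, and intervals $[e-2\eta_L,e+2\eta_L]\cap I$. Here $e\le E_*+2$ is an eigenvalue of the truncated operator of one of the at most $L_k^4$ boxes involved. Hence $\mathcal E(z)$ is a finite union of closed intervals whose left endpoints belong to a list of at most $C_\eps L_k^7$ numbers. For $k\ge k_*$, both $\mathcal E(z)$ and this list depend only on the sites in $\Lambda_{2L_k}(z)$.

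If $\mathcal E(z)\cap\mathcal E(z')$ is not empty, its minimum belongs to the list of one block and to the set of the other. For $|z-z'|>4L_k$ these two objects are independent. By \eqref{pk}, the probability of this event is at most $2C_\eps L_k^7L_k^{-q}$. Theorem \ref{thm:prob} is proved.\qed

\section{The band tail: proof of Theorem \ref{thm:tail}}\label{sec:tail}

Call a site $j$ \emph{low} if $v_j=0$, and let $p=\PP(v_0=0)\in(0,1)$. For a low site, let $r_j$ be the distance to the nearest other low site. Call it \emph{isolated} if $r_j\ge16$. Let $\om^{\rm h}$ be the configuration with no low site, and $\om^*$ the one whose only low site is $0$. Put $E_1=\inf\spec H_{\om^*}$. We prove the two bounds with $E_1$ in place of $E_0$. They imply that $E_1$ is the bottom of the support of $dN$, so that $E_0=E_1$. When infinitely many variables are raised below, we raise them one at a time and pass to the limit with \eqref{upper}.

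\smallskip\noindent\textbf{Step 1: The deepest wells.}
We apply \eqref{mono} to $\phi^0$. On a cell that is not low, $U^0_\om\ge U^0_{\om^{\rm h}}$. On a low cell $\square_j$ we have $U^0_\om\ge U^0_{\om^*}(\cdot-j)$, with a uniform positive margin if $j$ is not isolated. The configuration in which every site is low has potential $\phi^0_{\om^{\rm h}}-\delta$. Comparing $\om^*$ with it gives $U^0_{\om^*}\le U^0_{\om^{\rm h}}-c$ on $\square_0$, for some $c>0$.

These facts and \eqref{upper} show that $E_-=\inf_{\square_0}U^0_{\om^*}$. They also give $\tau>0$ such that $U^0_\om\ge E_-+3\tau$ outside the isolated low cells. We may assume $E_-+\tau<E_c$. By Theorem \ref{thm:screen}(1) and the variational principle, $E_1\to E_-$ as $\eps\to0$. So for small $\eps$ and $t$ we have $E_1+t\le E_-+\tau$, and for all $E\le E_1+t$,
\begin{equation}\label{forb}
 U_\om-E\ge\tau\qquad\text{outside the isolated low cells.}
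\end{equation}

\smallskip\noindent\textbf{Step 2: Upper bound.}
Define $r(t)$ by $\delta e^{-2m'r(t)}=2t$, and call a low site \emph{rare} if $r_j>r(t)$. Let $\psi$ be an eigenfunction with eigenvalue $E\le E_1+t$. We claim that if $x$ is at distance more than $1$ from all rare cells, then
\begin{equation}\label{grow}
 |\psi(x)|\le e^{-2|x'-x|}\,|\psi(x')|\qquad\text{for some }x'\ne x .
\end{equation}
If $B(x,1)$ meets no isolated low cell, this follows from \eqref{forb} and \eqref{tunnel}.

Otherwise $|x-j|<3$ for a low site with $16\le r:=r_j\le r(t)$. Let $Q=B(j,r/2)$, and raise all other low sites to $\delta$. By \eqref{lower},
\[
 U_\om\ge U_{\om^*}(\cdot-j)+\delta e^{-2m'r}\qquad\text{on }Q .
\]
Hence $H_Q-E\ge\frac\delta2e^{-2m'r}$. We apply \eqref{nonres} with $\zeta=1$ on $B(j,r/2-1)$, and then \eqref{tunnel} in balls of radius $r/8$. These balls lie in $\{4\le|\cdot-j|\le r-5\}$, which meets no low cell. For some $x'$ in this set we obtain
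\[
 |\psi(x)|\lesssim\eps^{-3/2}r^{3/2}e^{2m'r}e^{-r\sqrt\tau/(16\eps)}\,|\psi(x')| .
\]
Since $1\le|x'-x|\le r$, this proves \eqref{grow} for small $\eps$.

By \eqref{grow}, for any $x_0$ the function $|\psi|e^{-|\cdot-x_0|}$ attains its maximum within distance $1$ of a rare cell. Therefore
\[
 |\psi(x_0)|^2\lesssim\sum_{j\text{ rare}}e^{-2|x_0-j|}\sup_{B(j,3)}|\psi|^2 .
\]
By Theorem \ref{thm:main}, the spectrum up to $E_1+t$ is pure point. We sum over the eigenfunctions, use \eqref{Bessel}, integrate over $x_0\in\square_0$ and take expectations. For small $t$ this gives
\[
 N(E_1+t)\le C_\eps\,\PP(0\text{ is rare})\le C_\eps(1-p)^{r(t)^3}.
\]

\smallskip\noindent\textbf{Step 3: Lower bound.}
By \eqref{forb}, $E_1$ lies below the essential spectrum of $H_{\om^*}$. Its ground state decays exponentially by \eqref{tunnel}. Cutting it off gives a function supported in $B(0,r)$ with Rayleigh quotient at most $E_1+C_\eps e^{-cr}$. If $j$ is a low site with $r_j>3r$, then by \eqref{upper} the translate of this function to $j$ obeys a bound of the same form for $H_\om$. These translates have disjoint supports. Take $r=C'\log(1/t)$ with $C'$ large. The min-max principle and the ergodic theorem then give $N(E_1+t)\ge p(1-p)^{Cr^3}$ for small $t$. The proof of Theorem \ref{thm:tail} is complete.\qed

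\begin{remark}\label{rmk:Fermi}
This alloy also gives an example of localization at the Fermi level. Take $\theta=\theta_0=1$, so that $\mu=0$. Let $\sigma=\chi_0$, $\kappa_j=n(1)$ and $\delta>1+n(0)$. The host has $U^0=1$, so $E_c>0$ for small $p$ by Proposition \ref{prop:Ec}.

To see that $E_-<0$, put $h=\phi^0_{\om^{\rm h}}-\phi^0_{\om^*}$. This function is nonnegative and vanishes at infinity. We have $U^0_{\om^*}=1+h-\delta\chi_0$ and $-\Delta h=n(U^0_{\om^*})-n(1)$. If $E_-\ge0$, then $-\Delta h\le n(0)\chi_0$, and hence $h\le n(0)$. But then $U^0_{\om^*}\le1+n(0)-\delta<0$ on $\square_0$, a contradiction. Thus $E_-<\mu<E_c$.
\end{remark}

\appendix
\section{Resolvent kernel estimates}\label{app:res}

Define $t_0$ by $e^{\beta t_0}=2(\theta_0+1)$. Let $\Gamma$ be the positively oriented boundary of
\[
 \Big\{z:\ \operatorname{Re}z\ge-S'-1,\quad|\operatorname{Im}z|\le\frac\pi{2\beta}+(\operatorname{Re}z-t_0)_+\Big\}.
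\]
At each point of this region, $\operatorname{Re}e^{\beta z}\ge0$ or $|e^{\beta z}|\ge2\theta$. So $f_\theta$ is analytic there, and $|f_\theta(z)|\le2e^{-\beta\operatorname{Re}z}$.

\begin{lemma}\label{lem:kernel}
There is $a>0$ such that for $z\in\Gamma$ and $\|U\|_\infty\le S'$, the operator $R=(-\Delta+U-z)^{-1}$ satisfies
\[
 |R(x,y)|\lesssim(1+|z|)\,(1+|x-y|^{-1})\,e^{-a|x-y|}.
\]
The maps $x\mapsto R(x,\cdot)$ and $y\mapsto R(\cdot,y)$ are continuous into $L^2$. In particular, a product of two such resolvents with a bounded operator between them has a continuous kernel.
\end{lemma}

\begin{proof}
We use the Combes-Thomas argument. On $\Gamma$ we have $\dist(z,[-S',\infty))\gtrsim1+|z|$. Hence $\|R\|\lesssim(1+|z|)^{-1}$ and $\|\nabla R\|\lesssim1$. Conjugation by $e^{\xi\cdot x}$ with $|\xi|=a$ adds $2\xi\cdot\nabla-a^2$ to the operator. For a small $a<1$, a Neumann series therefore gives $\|e^{\xi\cdot x}Re^{-\xi\cdot x}\|\lesssim(1+|z|)^{-1}$.

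With $R_0=(1-\Delta)^{-1}$ and $\alpha=1+z-U$, the resolvent identity gives
\[
 R=R_0+R_0\,(\alpha+\alpha R\alpha)\,R_0 .
\]
The function $e^{a|x-\cdot|}R_0(x,\cdot)$ is in $L^2$. Taking $\xi$ in the direction of $x-y$, we bound the kernel of the second term by $C(1+|z|)e^{-a|x-y|}$. The continuity statements follow from those for $R_0$.
\end{proof}

\section{Existence of solution to the classical equation}\label{app:PB}

\begin{lemma}
For each $\om\in\Om$, equation \eqref{PB} has a unique bounded solution, and $\|\phi^0\|_\infty+\|\nabla\phi^0\|_\infty\lesssim1$.
\end{lemma}

\begin{proof}
The function $n$ is smooth, $n'<0$, $n(-\infty)=\infty$ and $n(\infty)=0$. So on any given ball of $L^\infty$, the map
\[
 \phi\mapsto(-\Delta+\lambda^2)^{-1}\big(\kappa+\lambda^2\phi-n(V-\phi)\big)
\]
preserves order and has Lipschitz constant less than $1$, provided $\lambda$ is large. This gives uniqueness.

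Let $\varphi$ be a periodic solution of $-\Delta\varphi=\sum_j\sigma(\cdot-j)-1$. For a large constant $t$, independent of $\om$, the function $\kappa_-\varphi-t$ is a subsolution of \eqref{PB} and $t$ is a supersolution. The map above therefore preserves the order interval between them and has a fixed point there. The gradient bound follows because $\phi^0$ and $\Delta\phi^0$ are uniformly bounded.
\end{proof}

\end{document}
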